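\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Free boundary MHD without tangency]{Well-posedness for the free boundary MHD equations without the tangency condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an incompressible, perfectly conducting droplet in vacuum whose magnetic field crosses the free surface. Existing well-posedness theories for MHD interfaces require the field to be everywhere tangent or everywhere transversal. A droplet cannot satisfy the second condition: the normal field changes sign along a polarity inversion line, where the boundary changes type. We show that well-posedness is decided on this line. Assume the Taylor sign condition there, and nowhere else. If the field lines touch the surface from the vacuum side along the whole line, then the problem is locally well-posed in $C^\infty$, whatever the field lines do in the interior. If at one point they touch it from the plasma side, then for a generic smooth body force there is no regular solution on any time interval. The second alternative includes an isolated star with a dipole field.
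\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns a droplet of ideal plasma whose magnetic field is allowed to leave it. The plasma fills a bounded domain $\Omega_t\subset\R^3$, whose boundary $\Gamma_t$ is diffeomorphic to a sphere and has outer normal $n$. With $D_t=\partial_t+v\cdot\nabla$ and $j=\curl B$, the velocity $v$, the magnetic field $B$ and the fluid pressure $p$ satisfy
\begin{equation}\label{mhd}
D_tv+\nabla p=j\times B+f,\qquad D_tB=B\cdot\nabla v,\qquad \dv v=\dv B=0\quad\text{in }\Omega_t .
\end{equation}
Here $f(t,x)$ is a given smooth body force, which may be zero. The field $H$ in the surrounding vacuum is determined by
\begin{equation}\label{vac}
\curl H=0,\quad \dv H=0,\quad H-H_*(t)\in L^2,\qquad H\cdot n=B\cdot n\ \text{ on }\Gamma_t,
\end{equation}
where $H_*(t)\in\R^3$ is a given smooth applied field, possibly zero. The surface moves with the fluid, and the stress is continuous across it:
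\begin{equation}\label{stress}
\big(p+\tfrac12|B|^2-\tfrac12|H|^2\big)\,n=(B\cdot n)(B-H)\quad\text{on }\Gamma_t .
\end{equation}

Perfect conductivity freezes the flux $B\cdot n\,dS$ into the surface, but it does not force this flux to vanish. If it does vanish, and $f=H_*=0$, then $H=0$ and we obtain the problem whose sharp well-posedness theory is due to Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. We are interested in the opposite situation, which is that of a magnetic star or of a drop in an applied field. When $B\cdot n\neq0$ on a dense set, \eqref{stress} is equivalent to
\begin{equation}\label{bc}
p=0,\qquad B=H\qquad\text{on }\Gamma_t .
\end{equation}
From now on, \emph{the problem} means \eqref{mhd}, \eqref{vac} and \eqref{bc}, together with the kinematic condition.

Write $\Omega=\Omega_0$, $\Gamma=\Gamma_0$ and $b=B_0$, let $N$ be the outer normal to $\Gamma$, and set $\beta=b\cdot N$. Since $\int_\Gamma\beta=0$, the \emph{polarity inversion line}
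\[
\Sigma=\{\beta=0\}\subset\Gamma
\]
is never empty. It is transported by the flow. The Taylor coefficient is
\[
a:=n\cdot(j\times B-\nabla p)=-n\cdot\nabla\big(p+\tfrac12|B|^2-\tfrac12|H|^2\big),
\]
and we only ask for its sign on $\Sigma$.

\medskip
{\bf Taylor sign condition.} At $t=0$ we have $a>0$ on $\Sigma$.

\subsection{The structure of the equations near the inversion line}
The following discussion is heuristic. Alfv\'en waves travel along field lines and are reflected where these lines meet the surface. The boundary is therefore noncharacteristic off $\Sigma$ and characteristic on $\Sigma$. The way in which field lines touch $\Gamma$ is measured by
\[
\sigma:=b\cdot\nabla_\Gamma\beta\qquad\text{on }\Sigma .
\]
Where $\sigma\ne0$ there are coordinates $(x,y,z)$ in which $b$ is parallel to $\partial_x$, and
\[
\Omega=\{z>x^2\}\ \text{ if }\sigma>0,\qquad \Omega=\{z<x^2\}\ \text{ if }\sigma<0 .
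\]

If $\sigma<0$, the grazing field line lies in the plasma. Following the usage in solar physics, we call such a point a \emph{bald patch}. A wave just below the grazing line passes through, while its neighbor just above is reflected, so one expects a discontinuity.

If $\sigma>0$, the nearby field lines are chords of length $2\sqrt z$, and a wave trapped on a chord has phase proportional to $t/\sqrt z$. One $z$ derivative then costs as much as three time derivatives. The averages over the chords behave quite differently. They feel no magnetic tension, and their only restoring force comes from $a$. The pressure and the vacuum field couple these two kinds of motion nonlocally.

\subsection{Scaling and function spaces}
This picture suggests that, when $\sigma>0$, the linearized equations lose a fixed proportion of their derivatives in the usual Sobolev spaces. We therefore use a different scale. Derivatives which are tangent to $\Gamma$ and respect the field lines near $\Sigma$ are \emph{light}, and have weight one. The derivatives $\partial_x$ and $\partial_z$ are \emph{heavy}, and have weights $K$ and $2K$ for a large constant $K$. In this scale the loss is bounded.

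We say that a solution is of class $W^{s,\infty}$, or smooth, if its flow map and pressure have this space-time regularity up to the boundary. As in any initial boundary value problem, smooth solutions need compatible data.

\begin{definition}
Let $(v_0,B_0,\Gamma_0)$ be smooth, with $\dv v_0=\dv B_0=0$. The equations \eqref{mhd} and the condition $p|_{\Gamma_t}=0$ determine all time derivatives at $t=0$, those of $p$ through Dirichlet problems. The data are \emph{compatible} if the resulting Taylor series satisfies $B=H$ on $\Gamma_t$ to infinite order.
\end{definition}

Every time slice of a smooth solution is compatible. Compatibility is unaffected if $f$ or $H_*$ is changed by a function which is flat at $t=0$.

\subsection{Historical remarks}
For $B\cdot n\equiv0$, a priori estimates go back to Hao and Luo \cite{HL}. Solutions were constructed in \cite{GW,LX}. The Hadamard theory in $H^s$, $s>\frac d2+1$, is due to \cite{IPTT}, and was recently complemented by Hao and Yang \cite{HY}. Tangential vacuum fields are treated in \cite{ST,SWZ,LX}.

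At the other extreme, uniformly transversal fields have been studied for a fixed wall \cite{YM}, for contact discontinuities \cite{MTT,WX2}, and for a resistive plasma with surface tension \cite{WX1}. The hypothesis $|B\cdot n|\ge c>0$ in these works excludes the boundary of a droplet. Linear symmetric systems whose boundary matrix changes rank were studied by Nishitani and Takayama \cite{NT} and by Secchi \cite{S}. We know of no earlier well-posedness theorem for a free boundary problem in which $B\cdot n$ changes sign.

The conditions \eqref{bc} are standard in the theory of magnetic stars and their oscillations \cite{F,Lee}. The expectation that bald patches produce current sheets comes from the study of coronal fields tied to a rigid photosphere \cite{LW,TPD}.

Several of our tools are classical. The quadratic form in Section~\ref{s:lin} is a time-dependent version of the energy principle \cite{BFKK}, written in Alinhac's good unknowns \cite{A}. Commuting Lie derivatives through the divergence-free constraint, and then applying a Nash--Moser iteration, follows Lindblad \cite{Lin}. The iteration uses an approximate inverse, as in Zehnder \cite{Z}. Counting $\partial_x$ as half of $\partial_z$ is in the spirit of \cite{Chen,IPTT}, and our weights resemble those in \cite{IT}. The main new ingredients are the regularity argument at $\Sigma$ in Section~\ref{s:heavy}, the scale in which it is tame, and the trace argument of Section~\ref{s:bald}.

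\subsection{Overview of the main results}
Below, $s_0$ is a large absolute constant.

\subsubsection{Uniqueness}
This requires no hypothesis on the field lines.

\begin{theorem}[Uniqueness]\label{t:uniq}
Two solutions of class $W^{s_0,\infty}$ with the same data agree for as long as $a>0$ on the inversion line.
\end{theorem}

\subsubsection{Well-posedness}
Our main result is the following.

\begin{theorem}[Local well-posedness]\label{t:main}
Let the data be compatible and satisfy the Taylor sign condition, and assume that $\min_\Sigma\sigma>0$. Then the problem has a unique smooth solution on some interval $[0,T]$ with $T>0$. If a sequence of compatible data converges in $C^\infty$ to the given data, then after finitely many terms the corresponding solutions exist on a common interval and converge in $C^\infty$.
\end{theorem}

The field may have zeros, closed lines or chaotic lines in the interior. The coefficient $a$ may be negative off $\Sigma$. Remark~\ref{r:flute} shows that the potential energy is not bounded from below if $a<0$ at a point of $\Sigma$.

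\subsubsection{Nonexistence}
The geometric hypothesis cannot be dropped. Let $\mathcal X$ be the Fr\'echet space of smooth forces on $[0,1]\times\R^3$ which are flat at $t=0$.

\begin{theorem}[Bald patches]\label{t:bald}
Let the data be compatible and satisfy the Taylor sign condition, and assume that $\min_\Sigma\sigma<0$. Then for all $f_1$ in a residual subset of $\mathcal X$, the problem with force $f+f_1$ has no solution of class $W^{s_0,\infty}$ on any interval $[0,T]$ with $T>0$.
\end{theorem}

Under the Taylor sign condition, these two theorems leave only the borderline case $\min_\Sigma\sigma=0$. This case contains the tangential fields of \cite{IPTT}, and we do not address it. We also do not pursue optimal regularity, and gravity enters only through the given force $f$.

An axisymmetric vacuum field has the form $H=\nabla\psi\times\nabla\varphi$, where $(\varpi,\varphi,x_3)$ are cylindrical coordinates and $\psi=0$ on the axis.

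\begin{corollary}[Isolated stars]\label{c:star}
Let $H_*=0$, and consider compatible axisymmetric data with $\beta\not\equiv0$ which satisfy the Taylor sign condition. If the maximum of $|\psi|$ along a meridian of $\Gamma$ is nondegenerate, then the conclusion of Theorem~\ref{t:bald} holds.
\end{corollary}

\begin{remark}
Both alternatives occur.
\begin{enumerate}
\item The unit ball at rest, with $B=H=H_*=e_3$, $f=-x$ and $p=\frac12(1-|x|^2)$, has $a=\sigma=1$.
\item With $f=0$, take an irrotational affine flow $x\mapsto\mathsf A(t)x$ of an ellipsoid \cite{Sid} which is not at rest, and put $B=H=H_*(t)=\mathsf A(t)e_3$. Again $a>0$ and $\sigma>0$.
\item Let $\psi=\frac12\varpi^2(5-3|x|^2)$ in the unit ball and $\psi=\varpi^2|x|^{-3}$ outside. This is the dipole field of \cite{F}, and $j\times B=15\nabla\psi$. It is a static solution for $f=-\nabla(15\varpi^2+\frac12|x|^2)$, with $a=1+30\varpi^2$ and $\sigma=-2$.
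\end{enumerate}
By Theorem~\ref{t:main}, the first two solutions can be continued from $t\le0$ under any smooth continuation of $f$ and $H_*$. The time slices of these continuations provide infinite dimensional families of compatible data.
\end{remark}

\subsection{Outline of the paper}
Section~\ref{s:lin} contains the linearization and its energy estimate, and Section~\ref{s:not} introduces the function spaces. Uniqueness is proved in Section~\ref{s:diff}. Section~\ref{s:high}, the core of the paper, gives tame bounds for the linearized problem, which are used in Section~\ref{s:ex} to prove Theorem~\ref{t:main}. Bald patches are treated in Section~\ref{s:bald}. The properties of the function spaces are proved in the appendix.

\section{A reformulation of the problem and its linearization}\label{s:lin}

\subsection{Lagrangian formulation}
Let $U=(X,p)$ be a pair of functions of time and of the label in $\overline\Omega$, with $X(t)$ close to the identity. Put $\mathsf J=\det\nabla X$. Define $v$ and $B$ on $X(t,\Omega)$ by
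\[
v\circ X=\dot X,\qquad B\circ X=\mathsf J^{-1}\,b\cdot\nabla X,
\]
and define $H$ by \eqref{vac}. Then the flux of $B$ is frozen. The problem becomes $\cF(U)=0$, where $\cF=(\cF_1,\dots,\cF_4)$ is given by
\begin{align*}
\cF_1&=X^*(D_tv+\nabla p-j\times B-f),&\cF_2&=\mathsf J-1,\\
\cF_3&=p|_\Gamma,&\cF_4&=\big(X^*(B-H)\big)^\top .
\end{align*}
Here $X^*$ is the pull-back of one-forms, and $\top$ denotes the tangential part on $\Gamma$.

We extend $X$ outside $\Omega$ by adding to the identity a cutoff of the harmonic extension of $(X-\mathrm{id})|_\Gamma$. We set $g=\nabla X^T\nabla X$ in $\Omega$ and $A=\mathsf J(\nabla X^T\nabla X)^{-1}$ outside. For a divergence-free field $Q\in L^2(\Omega)$, let $\phi=\phi[Q]\in\dot H^1(\Omega^c)$ solve
\[
\dv(A\nabla\phi)=0\ \text{ in }\Omega^c,\qquad A\nabla\phi\cdot N=Q\cdot N\ \text{ on }\Gamma .
\]
Then $\|\nabla\phi\|_{L^2}\lesssim\|Q\|_{L^2}$. The pull-back of $H$ solves a problem of the same kind. By Schauder theory there is an $r_0$ such that $\cF$ is a $C^2$ map from $C^{r_0}$ to $C^3$.

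\subsection{The linearized equations}
We describe a variation $W=(\delta X,\delta p)$ by the good unknowns
\[
\eta=(\nabla X)^{-1}\delta X,\qquad \pi=\delta p-\eta\cdot\nabla p .
\]
For a vector field $Y$ write $\cL_Y\eta=\curl(\eta\times Y)$. If $\dv\eta=0$, this is the Lie derivative of $\eta$ as a vector density. Put
\[
Q=\cL_b\eta,\qquad q=gQ,\qquad\phi=\phi[Q],\qquad\eta_N=\eta\cdot N .
\]
The linear system $L(\eta,\pi)=G$ which we will solve is
\begin{equation}\label{lin}
\begin{cases}
g\ddot\eta+C_1\dot\eta+C_0\eta+C_2Q+\nabla\pi-\curl q\times b=G_1&\text{in }\Omega,\\
\dv\eta=G_2&\text{in }\Omega,\\
\pi-\kappa\eta_N=G_3,\qquad (q-\nabla\phi)^\top-\eta_N\gamma=G_4&\text{on }\Gamma .
\end{cases}
\end{equation}
Here $\kappa=-\partial_Np$ and $\gamma=N\times\curl X^*B$. The matrices $C_i$ are smooth functions of finitely many derivatives of $X$ and $b$; their form plays no role.

\begin{lemma}\label{l:lin}
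After increasing $r_0$, and for $U$ in a bounded subset of $C^{r_0}$,
\[
\|\cF'(U)W-L(\eta,\pi)\|_{C^3}\lesssim\|\cF(U)\|_{C^{r_0}}\|W\|_{C^{r_0}} .
\]
\end{lemma}

\begin{proof}
Let $\xi\circ X=\delta X$, and denote Eulerian variations by primes, so that $\pi=p'\circ X$. The variation of $X^*\omega$ is the pull-back of $\omega'$ plus the Lie derivative of $\omega$ along $\xi$. Since the flux is frozen, $B'=\curl(\xi\times B)$, and its pull-back as a density is $Q$.

For $\cF_1$ we have
\[
\omega'=D_t^2\xi-\xi\cdot\nabla D_tv+\nabla p'-\curl B'\times B-j\times B',
\]
while the Lie derivative is bilinear in $(\xi,\cF_1)$. Next, $\delta\cF_2=\dv(\mathsf J\eta)$ and $\delta\cF_3=\pi+\eta_N\partial_Np+\eta^\top\cdot\nabla\cF_3$.

The Lie derivative of $B-H$ is $j\times\xi+\nabla(\xi\cdot(B-H))$. On the boundary, $B-H$ is tangential and is given by $\cF_4$, and $j\cdot n$ is its surface curl. Modulo bilinear terms, only the normal part of $\xi$ in $j\times\xi$ therefore contributes to $\delta\cF_4$. This gives $-\eta_N\gamma$.

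Varying $H\cdot n=B\cdot n$ shows that $(H'-B')\cdot n$ is, up to sign, the surface divergence of $(\xi\cdot n)(B-H)$. Hence $X^*H'-\nabla\phi$ is also bilinear in $(\xi,\cF_4)$. Finally, we replace $\mathsf J$ by $1$ in the interior coefficients.
\end{proof}

\subsection{The linearized energy}
Define a bounded, symmetric, coercive operator $\cK$ on divergence-free $L^2$ fields by
\[
\langle\cK Q,\tilde Q\rangle=\int_\Omega gQ\cdot\tilde Q+\int_{\Omega^c}A\nabla\phi[Q]\cdot\nabla\phi[\tilde Q].
\]
For $\zeta\in H^1(\Omega)$, integration by parts gives
\begin{align*}
-\int_\Omega(\curl q\times b)\cdot\zeta&=\int_\Omega q\cdot\cL_b\zeta+\int_\Gamma(N\times q)\cdot(\zeta\times b),\\
\int_\Gamma(N\times\nabla\phi)\cdot(\zeta\times b)&=-\int_\Gamma\phi\,\cL_b\zeta\cdot N=\int_{\Omega^c}A\nabla\phi\cdot\nabla\phi[\cL_b\zeta].
\end{align*}
Also, $(N\times w)\cdot(\zeta\times b)=(w\cdot b)\zeta_N-\beta\,w\cdot\zeta$.

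At $t=0$ we have $\kappa+\gamma\cdot b=a$. Thus, under the Taylor sign condition, for short times and a large constant $C$,
\[
\tilde a:=\kappa+\gamma\cdot b+C\beta^2\ge c>0\qquad\text{on all of }\Gamma .
\]
Set $M\eta=-\eta_N(\gamma+C\beta N)$ and
\[
\mathfrak a_\epsilon(\eta,\zeta)=\langle\cK\cL_b\eta,\cL_b\zeta\rangle+\int_\Gamma\tilde a\,\eta_N\zeta_N+\epsilon\int_\Omega\nabla\eta:\nabla\zeta .
\]
The weak form of \eqref{lin} is $\dv\eta=G_2$ together with the following identity, for $\epsilon=0$:
\begin{multline}\label{weak}
\int_\Omega(g\ddot\eta+C_1\dot\eta+C_0\eta+C_2Q)\cdot\zeta+\mathfrak a_\epsilon(\eta,\zeta)+\int_\Gamma\beta\,M\eta\cdot\zeta\\
=\int_\Omega\pi\dv\zeta+G_1\cdot\zeta-\int_\Gamma(G_3+G_4\cdot b)\zeta_N-\beta\,G_4\cdot\zeta .
\end{multline}
For divergence-free fields put $\|\zeta\|_{\mathcal V}^2=\|\zeta\|_{L^2}^2+\mathfrak a_\epsilon(\zeta,\zeta)$, and let $E(\eta)^2=\|\dot\eta\|_{L^2}^2+\|\eta\|_{\mathcal V}^2$.

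\begin{proposition}\label{p:energy}
Let $0\le\epsilon\le1$. Suppose that $\eta\in C^2_tH^1$ is divergence-free, that
\[
\int_\Omega g\ddot\eta\cdot\zeta+\mathfrak a_\epsilon(\eta,\zeta)=\ell_1(\zeta)+\ell_2(\zeta)
\]
for all divergence-free $\zeta\in H^1$, and that $\eta$ and $\ell_2$ vanish for $t\le0$. Then, uniformly in $\epsilon$,
\[
E(\eta)(t)^2\lesssim\int_0^t\|\ell_1\|_{L^2}^2+\|\dot\ell_2\|_{\mathcal V'}^2 .
\]
\end{proposition}

\begin{proof}
Take $\zeta=\dot\eta$ and integrate $\ell_2(\dot\eta)$ by parts in time. Then use $\|\ell_2(t)\|_{\mathcal V'}\lesssim\int_0^t\|\dot\ell_2\|_{\mathcal V'}$ and Gr\"onwall's inequality.
\end{proof}

We speak of terms of \emph{type one} and \emph{type two}, according to whether they are placed in $\ell_1$ or in $\ell_2$. The $C_i$ terms in \eqref{weak} are of type one. Since $\dv b=0$,
\begin{equation}\label{cross}
\int_\Gamma\beta\,M\eta\cdot\zeta=\int_\Omega\big(b\cdot\nabla(M\eta)\big)\cdot\zeta+\int_\Omega M\eta\cdot(b\cdot\nabla\zeta).
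\end{equation}
As $b\cdot\nabla\eta=\cL_b\eta+\eta\cdot\nabla b$ for divergence-free $\eta$, these two terms are of type one and two respectively, each of size $O(E(\eta))$. The term $\beta G_4\cdot\zeta$ is treated in the same way, after extending $G_4$ to $\Omega$. The remaining boundary term is of type two.

\begin{corollary}\label{c:l2}
A sufficiently regular solution of \eqref{lin} which vanishes for $t\le0$ satisfies, in space-time norms,
\[
\|(\eta,\dot\eta,\ddot\eta,Q,\pi,\nabla\phi)\|_{L^2}\lesssim\|(G_1,\dot G_1)\|_{L^2}+\|(G_2,G_3,G_4)\|_{C^3}.
\]
\end{corollary}

\begin{proof}
Subtract $\nabla\Delta^{-1}G_2$ from $\eta$, where $\Delta^{-1}$ is the Dirichlet inverse. Apply Proposition~\ref{p:energy} to \eqref{weak} and to its time derivative. To bound $\pi$, choose $\zeta$ in \eqref{weak} with $\dv\zeta=\pi$ and $\|\zeta\|_{H^1}\lesssim\|\pi\|_{L^2}$.
\end{proof}

\section{Notation and function spaces}\label{s:not}

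\subsection{Coordinates at the inversion line}\label{s:coord}
Near a point of $\Sigma$ with $\sigma\ne0$, the set $\Sigma$ is a curve, and $b$ is tangent to $\Gamma$ and transversal to this curve. Take flow box coordinates in which $b=\partial_x$ and $\Sigma=\{x=z=0\}$. Then $\Gamma=\{z=h(x,y)\}$ with $h=h_x=0$ on $x=0$, and we may orient $z$ so that $h_{xx}>0$. Replacing $x$ by $x\sqrt{h/x^2}$, we arrive at
\[
b=\mu\,\partial_x,\quad\mu>0,\qquad\Gamma=\{z=x^2\}.
\]
The plasma lies in $\{z>x^2\}$ if $\sigma>0$, and in $\{z<x^2\}$ if $\sigma<0$. If $\min_\Sigma\sigma>0$, each component of $\Sigma$ has one such chart, with $y$ periodic. The vector fields
\[
\partial_y,\qquad S=x\partial_x+2z\partial_z,\qquad V=\partial_x+2x\partial_z
\]
are tangent to $\Gamma$, and the first two preserve the direction of $b$.

We transform $\eta$ and $Q$ as vector densities and $q$ as a one-form, and we absorb Jacobians into the coefficients and the data. Then
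\begin{equation}\label{Q}
Q^x=-\partial_y(\mu\eta^y)-\partial_z(\mu\eta^z),\qquad Q^y=\partial_x(\mu\eta^y),\qquad Q^z=\partial_x(\mu\eta^z).
\end{equation}
Together with $\dv\eta=G_2$, this expresses $\mu\partial_x\eta-Q$ in terms of $\eta$ and $G_2$, without derivatives. Put
\[
\Pi=\pi+\mu q_x,\qquad F=G_1-g\ddot\eta-C_1\dot\eta-C_0\eta-C_2Q .
\]
The momentum equation reads
\begin{equation}\label{mom}
\partial_i\Pi-\mu\,\partial_xq_i-q_x\,\partial_i\mu=F_i,\qquad i\in\{x,y,z\},
\end{equation}
and its $x$ component is simply $\partial_x\pi=F_x$. We parametrize $\Gamma$ by $(x,y)$ and write $\nu(Y)=(Y^z-2xY^x)|_\Gamma$ and $\nu=\nu(\eta)$. The boundary conditions become
\begin{equation}\label{bcx}
\begin{aligned}
\pi&=\kappa\nu+G_3,&q_y&=\partial_y\phi+\gamma_y\nu+G_{4,y},\\
\nu(Q)&=\nu(A\nabla\phi),&q_x+2xq_z&=V\phi+\gamma_x\nu+G_{4,x}.
\end{aligned}
\end{equation}

\subsection{Light and heavy derivatives}
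In the rest of this section, and in Sections~\ref{s:high} and \ref{s:ex}, we assume that $\min_\Sigma\sigma>0$. Fix a finite family $\cZ$ of \emph{light} vector fields. It consists of $\partial_t$ and of smooth, compactly supported, time independent fields on $\R^3$ which are tangent to $\Gamma$. We require two properties:
\begin{enumerate}
\item near $\Sigma$, the only nonzero spatial members of $\cZ$ are $\partial_y$ and $S$;
\item on $\overline\Omega\setminus\Sigma$, the spatial members of $\cZ$ together with $b$ span $\R^3$.
\end{enumerate}
These are consistent, because $\partial_y$, $S$ and $\partial_x$ are independent where $z>0$. We write $Z^I$ for a word of length $|I|$ in $\cZ$. By (1), (2) and a partition of unity, every iterated Lie derivative of $b$ along $\cZ$ has the form
\begin{equation}\label{bI}
b_I=c_I\,b+Y_I,
\end{equation}
where $c_I$ is smooth and $Y_I$ is a combination of the spatial members of $\cZ$ with smooth coefficients.

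The \emph{heavy} norm $\cH^k$ is the $H^k(\Omega)$ norm away from $\Sigma$. Near $\Sigma$ it is
\begin{equation}\label{Hk}
\sum_{i+e+l\le k}\big\|z^{(i+e+2l-k)_+/2}\,\partial_x^i\partial_y^e\partial_z^lu\big\|_{L^2}.
\end{equation}
The two pieces are joined by a partition of unity. Let $K$ be the absolute constant fixed in Section~\ref{s:heavy}. On a time interval $[-T_0,T]$, with $0<T\le T_0$, we set
\[
\|u\|_m=\sum_{|I|+Kk\le m}\|Z^Iu\|_{L^2_t\cH^k}.
\]
On $\Gamma$ and on $\Omega^c$ we use the same formula with $H^k$ in place of $\cH^k$. A term in this sum is said to have \emph{weight} $|I|+Kk$. All constants below are independent of $T$.

\begin{lemma}\label{l:spaces}
The following properties hold.
\begin{enumerate}
\item $\|u\|_{H^l}\lesssim\|u\|_{2Kl}$ and $\|u\|_m\lesssim\|u\|_{H^m}$, with space-time Sobolev norms.
\item For $m\in K\mathbb N$ with $m\ge K$, we have $\|u\|_m^2\lesssim\|u\|_{m-K}\|u\|_{m+K}$.
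\item Derivatives of weight $w$ are bounded pointwise by $\|u\|_{w+4K}$.
\item There is an $r$ such that, if $\|U\|_r\lesssim1$, then $\cF(U)$ and the coefficients of $L$ are bounded in $\|\cdot\|_m$ by $C_m(1+\|U\|_{m+r})$.
\item For large $\theta$ there are linear operators $J_\theta$ on functions vanishing for $t\le0$, which preserve this property and satisfy
\[
\|J_\theta u\|_{m+l}\lesssim\theta^l\|u\|_m,\qquad\|u-J_\theta u\|_{H^l}\lesssim\theta^{-8}\|u\|_{H^{l+8}} .
\]
\end{enumerate}
\end{lemma}

\subsection{Calculus on chords}
Consider functions of $(x,z)$ on $\{z\ge x^2\}$ which are smooth away from the origin and supported near it. Here $\cH^k$ denotes \eqref{Hk} without the $y$ variable. We identify a function of $z$ with the even function of $x$ obtained by restricting it to $\Gamma$. For such a function $u$, and for $h=h(x)$, put
\[
u^0(z)=u(0,z),\qquad\av u(z)=\frac1{2\sqrt z}\int_{-\sqrt z}^{\sqrt z}u\,dx,\qquad[h](x)=\frac{h(x)-h(-x)}{2x}.
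\]
Thus $\av{\partial_xu}=[u|_\Gamma]$. These operations commute with $S$ up to constant multiples of themselves.

\begin{lemma}\label{l:chord}
For $k\ge0$, with $H^k=H^k(\R_x)$, the following bounds hold.
\begin{enumerate}
\item $\|x\av u\|_{H^k}\lesssim\|u\|_{\cH^k}$. If $u=u(z)$, the two sides are comparable.
\item $\|\av u\|_{H^k}+\|u|_\Gamma\|_{H^k}\lesssim\|u\|_{\cH^{k+1}}$.
\item $\|u-u^0\|_{\cH^{k+1}}\lesssim\|\partial_xu\|_{\cH^k}+\|S\partial_xu\|_{\cH^k}$.
\item $\|[h]\|_{H^k}\lesssim\|h\|_{H^{k+1}}$ and $\|xh\|_{H^{k+1}}\lesssim\|h\|_{H^k}+\|Sh\|_{H^k}$.
\item Replacing $\partial_x$ by $V$ in \eqref{Hk} gives an equivalent norm.
\end{enumerate}
\end{lemma}

\section{Difference estimates and uniqueness}\label{s:diff}

No hypothesis on $\sigma$ is used in this section.

\begin{theorem}[Difference bounds]\label{t:diff}
Let $U$ and $\tilde U$ be solutions of class $W^{s_0,\infty}$ on $[0,T]$ with the same data, and with forces $f$ and $f+h$, where $h\in\mathcal X$. Assume that $X$ stays close to the identity and that the Taylor coefficient of $U$ stays positive on $\Sigma$. If $\varrho=\|h\|_{C^{r_0}}$ is small in terms of the two $W^{s_0,\infty}$ norms, then $W=\tilde U-U$ satisfies $\|W\|_{L^2}\lesssim\varrho$, and its good unknowns satisfy
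\begin{equation}\label{diffeq}
L(\eta,\pi)=(X^*h,0,0,0)+O_{C^3}(\varrho^{9/5}).
\end{equation}
\end{theorem}

\begin{proof}
The two solutions have the same Taylor coefficients at $t=0$, up to an order which grows with $s_0$. We extend $W$ by zero to $t<0$, and put $d(t)=\|W\|_{L^2([0,t]\times\Omega)}$. If $s_0$ is large, interpolation gives $\|W\|_{C^{r_0}}\lesssim d(t)^{9/10}$ up to time $t$.

We have $\cF(U)=0$ and $\cF(\tilde U)=(\tilde X^*h,0,0,0)$. While $d$ is small, Taylor's formula and Lemma~\ref{l:lin} give
\[
L(\eta,\pi)=(X^*h,0,0,0)+O_{C^3}\big(d^{9/5}+\varrho\,d^{9/10}\big).
\]
Corollary~\ref{c:l2} then yields $d\lesssim\varrho+d^{9/5}$. Since $d$ is continuous and $d(0)=0$, it follows that $d\lesssim\varrho$.
\end{proof}

Theorem~\ref{t:uniq} follows by taking $h=0$ and relabeling the particles on successive short time intervals.

\section{Higher energy bounds}\label{s:high}

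In this section $U$ is smooth, $X$ is close to the identity, $\|U\|_r\lesssim1$, and $\tilde a\ge c>0$. The constant $r\in K\mathbb N$ is large but fixed.

\begin{theorem}[Tame bounds]\label{t:tame}
For smooth $G$ vanishing for $t\le0$, the system \eqref{lin} has a unique smooth solution vanishing for $t\le0$. For $m\in K\mathbb N$ it satisfies
\[
\|(\eta,\pi)\|_m\lesssim_m\|G\|_{m+r}+(1+\|U\|_{m+r})\|G\|_r .
\]
\end{theorem}

Uniqueness follows from Corollary~\ref{c:l2}. To keep track of products, fix $m\ge K$ and put
\[
\delta=\|G\|_r,\qquad\Lambda^m=1+\|U\|_{m+r}+\delta^{-1}\|G\|_{m+r}.
\]
By Lemma~\ref{l:spaces}, if $r$ is large, then for $w\le m+3K$,
\begin{equation}\label{coef}
\text{derivatives of weight $w$ of the coefficients and of $\delta^{-1}G$ are }O\big(\Lambda^{(w-3K)_+}\big)
\end{equation}
pointwise. We will prove that
\begin{equation}\label{goal}
\|Z^I(\eta,Q,\pi)\|_{L^2_t\cH^k}\lesssim\delta\Lambda^{|I|+Kk},\qquad|I|+Kk\le m .
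\end{equation}
This gives the stated bound. Since $m$ is arbitrary, it also gives smoothness.

\subsection{Light derivatives}

\begin{proposition}\label{p:light}
There is a weak solution of \eqref{lin} such that, for $|I|\le m$,
\[
\|Z^I(\eta,Q,\pi)\|_{L^2}+\|Z^I\nabla\phi\|_{L^2}+\|Z^I\eta_N\|_{L^2(\R_t\times\Gamma)}\lesssim\delta\Lambda^{|I|}.
\]
\end{proposition}

\begin{proof}
The light derivatives of $\nabla\Delta^{-1}G_2$ are bounded in $H^1$ by those of $G_2$ in $L^2$. After subtracting this field from $\eta$, it produces terms of the same form as the lower order terms treated below, with known bounds. So we may assume that $G_2=0$.

Take $\epsilon>0$. The norm of $\mathcal V$ is then equivalent to that of $H^1$, and Galerkin's method solves \eqref{weak} for divergence-free $\zeta$. The solution is smooth in time with values in $H^1$. Because $\dv:H^1\to L^2$ is onto, there is a unique $\pi\in L^2$ for which \eqref{weak} holds for all $\zeta\in H^1$. The flows of the spatial fields in $\cZ$ preserve $\Omega$, and act on divergence-free $H^1$ fields by push-forward of densities. Difference quotients along them show that all iterated Lie derivatives $\eta_I$ belong to $H^1$, and that $Z^I\pi\in L^2$.

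It remains to find bounds which are uniform in $\epsilon$. Let $E_l=\sum_{|I|\le l}E(\eta_I)$. We claim that
\begin{equation}\label{El}
\sup_tE_l\lesssim\delta\Lambda^{(l-1)_+},\qquad l\le m+1 .
\end{equation}
Each term of \eqref{weak} is invariant when its arguments and coefficients are simultaneously transported by a diffeomorphism preserving $\Omega$. Hence $\eta_I$, for $|I|=l$, satisfies \eqref{weak} with differentiated data and with extra terms. In these, $i\ge1$ Lie derivatives fall on the coefficients, and $\eta_{I'}$ appears with $|I'|=l-i$. We treat them in turn.

The extra inertial terms involve $\ddot\eta_{I'}$. They are of type one, of size $E_{l-i+1}$, and the same is true of the $C_i$ terms by \eqref{bI}. The terms coming from $\tilde a$ and from $\epsilon\nabla\eta:\nabla\zeta$ are of type two, of size $E_{l-i+1}$. Since $\cZ$ is tangent to $\Sigma$, and $\beta$ is a defining function of $\Sigma$ in $\Gamma$, the Lie derivatives of $\beta$ are smooth multiples of $\beta$. Thus \eqref{cross} applies to the terms coming from $M$.

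The magnetic terms have the form
\[
\langle\cK_{I_1}\cL_{b_{I_2}}\eta_{I'},\cL_{b_{I_3}}\zeta\rangle,\qquad|I_1|+|I_2|+|I_3|=i .
\]
The operator $\cK$ depends analytically on $(g,A)\in L^\infty$. So its Lie derivatives $\cK_{I_1}$ are bounded on $L^2$ by products of sup norms of light derivatives of $g$ and $A$. We split $b_{I_2}$ and $b_{I_3}$ as in \eqref{bI}, and use
\[
\cL_{cb}\zeta=c\,\cL_b\zeta+\nabla c\times(\zeta\times b).
\]
If the test field is differentiated along $cb$, the term is of type two and of size $E_{l-i+1}$. If it is differentiated along a light field $Y$, we use invariance once more:
\[
\langle\cK_{I_1}R,\cL_Y\zeta\rangle=-\langle\cK_{I_1}\cL_YR,\zeta\rangle-\langle(\cL_Y\cK_{I_1})R,\zeta\rangle .
\]
This is of type one. Its size is $E_{l-i+1}$ if $R=\cL_{cb}\eta_{I'}$. If $R=\cL_{Y'}\eta_{I'}$ with $Y'$ light, its size is $E_{l-i+2}$; but then both $I_2$ and $I_3$ are nonempty, so $i\ge2$.

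In all cases the size is to be multiplied by coefficient bounds from \eqref{coef}. Whenever $E_l$ itself occurs, these are $O(1)$. Now \eqref{El} follows from Proposition~\ref{p:energy}, Gr\"onwall's inequality and induction on $l$.

Testing the differentiated identity with general $\zeta\in H^1$ bounds $Z^I\pi$ in terms of $E_{l+1}$ and lower order terms. Differentiating the Neumann problem bounds $Z^I\nabla\phi$. Finally, we let $\epsilon\to0$ and pass to a weak limit.
\end{proof}

\subsection{Regularity away from the inversion line}\label{s:away}
Near a point of $\overline\Omega\setminus\Sigma$, either $\cZ$ spans all directions, or there is a frame $(Z_1,Z_2,b)$ with $Z_1,Z_2\in\cZ$. In the second case, let $\omega$ be the covector with $\omega(Z_1)=\omega(Z_2)=0$ and $\omega(b)=1$. In the direction $\omega$, the symbol of the pair $(\nabla\pi-\curl q\times b,\ \dv Q)$ is
\[
(\pi,q)\mapsto\big((\pi+q\cdot b)\,\omega-q,\ \omega\cdot g^{-1}q\big),
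\]
which is invertible. Also, $b\cdot\nabla\eta=Q+\eta\cdot\nabla b+bG_2$.

In both cases, therefore, $\nabla(\eta,Q,\pi)$ is a combination of the data and of at most two light derivatives of $(\eta,Q,\pi)$. By induction on $k$ and $|I|$, on closed sets disjoint from $\Sigma$ we obtain \eqref{goal}, with each further heavy derivative costing at most two light ones. Elliptic regularity gives corresponding local bounds for $\nabla\phi$.

The solution is thus smooth off $\Sigma$. Since $\beta\neq0$ on $\Gamma\setminus\Sigma$, reversing the integration by parts which led to \eqref{weak} shows that the boundary conditions hold there.

\subsection{Regularity at the inversion line}\label{s:heavy}
We work in the coordinates of Section~\ref{s:coord}. Errors due to cutoffs are supported away from $\Sigma$ and are covered by Section~\ref{s:away}, so we do not display them. We will use the following elliptic estimate.

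\begin{lemma}\label{l:dc}
Let $\mathsf A(x,d)$ be a bounded, uniformly positive $2\times2$ matrix which is Lipschitz in $x$. Let $u\in L^2(\R^2)$ solve $\curl u=f_1$ and $\dv(\mathsf Au+f_3)=f_2$. Then, for $s\in\{\frac12,1\}$,
\[
\|\langle D_x\rangle^su\|_{L^2}\lesssim\|u\|_{L^2}+\|\langle D_x\rangle^s(f_1,f_2)\|_{H^{-1}}+\|\langle D_x\rangle^sf_3\|_{L^2}.
\]
In particular, $f_1$ and $f_2$ may be sums of an $L^2$ function and a layer $h(x)\delta_{d=0}$ with $h\in H^{s-1/2}$.
\end{lemma}

\begin{proof}
By Fourier analysis, $u=\nabla\psi+u'$ with $\|u'\|_{L^2}\lesssim\|f_1\|_{H^{-1}}+\|u\|_{H^{-1}}$ and $\|\psi\|_{L^2}\lesssim\|u\|_{H^{-1}}$. Testing the second equation with $\psi$ gives
\[
\|u\|_{L^2}\lesssim\|u\|_{H^{-1}}+\|(f_1,f_2)\|_{H^{-1}}+\|f_3\|_{L^2}.
\]
Apply this to a regularization of $\langle D_x\rangle^su$, and use the fact that $[\langle D_x\rangle^s,\mathsf A]$ is bounded on $L^2$.
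\end{proof}

We now prove the following statement by induction on $k$:
\begin{equation}\tag{$\mathrm P_k$}
\eta,Q,\pi\in\cH^k,\qquad\nabla\phi\in H^k,\qquad\nu\in H^k .
\end{equation}
Here the spaces refer to the variables $(x,z)$, or to $x$ alone on $\Gamma$. Membership means that every light derivative $Z^I$ belongs to the space, with $L^2_{t,y}$ norm $O(\delta\Lambda^{Kk+|I|})$ whenever the exponent is at most $m$. Proposition~\ref{p:light} is $(\mathrm P_0)$.

Assume $(\mathrm P_0),\dots,(\mathrm P_k)$. In the five steps below, membership has the same meaning, except that the bound is $\delta\Lambda^{Kk+|I|+c}$. The number $c$ counts the extra light derivatives used so far. Each deduction increases $c$ by an amount independent of $k$ and $I$, and \emph{we fix $K\ge2$ to exceed the final value of $c$}.

Multiplication by a coefficient preserves these bounds. Indeed, if $i\ge1$ heavy derivatives fall on the coefficient, they cost at most $\Lambda^{K(i-1)}$ by \eqref{coef}. The other factor is then $i$ orders lower, and is controlled by an earlier stage of the induction. Note also that $F\in\cH^k$ and $\partial_x\eta\in\cH^k$.

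\medskip
\textbf{Step 1: The pressure and $q_y$.}
We first observe that
\begin{equation}\label{transport}
\partial_xu\in\cH^k\ \text{ and }\ u|_\Gamma\in H^k\qquad\Longrightarrow\qquad u\in\cH^{k+1}.
\end{equation}
Indeed, $u-u^0\in\cH^{k+1}$ by Lemma~\ref{l:chord}(3). Taking traces gives $u^0\in H^k$. Hence $xu^0\in H^{k+1}$ by (4), and $u^0\in\cH^{k+1}$ by (1).

By \eqref{mom}, $\partial_x\pi$ and $\partial_xq_y$ belong to $\cH^k$. Since $\partial_y$ is light, $\partial_y\phi|_\Gamma\in H^{k+1/2}$. Thus \eqref{bcx} and \eqref{transport} give
\[
\pi,\ q_y\in\cH^{k+1}.
\]

\textbf{Step 2: A planar transmission problem.}
In the plasma, let $\mathsf A$ be the $(x,z)$ block of $g^{-1}$. Define $\tilde q=(\tilde q_x,\tilde q_z)$ by the conditions
\[
\tilde q_x=\Pi/\mu,\qquad(\mathsf A\tilde q)^z=Q^z .
\]
Then $\tilde q-(q_x,q_z)$ and $(\mathsf A\tilde q)^x-Q^x$ are linear combinations of $\pi$ and $q_y$. By Step~1, the $z$ component of \eqref{mom}, and $\dv Q=0$,
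\begin{equation}\label{dc}
\partial_z\tilde q_x-\partial_x\tilde q_z\in\cH^k,\qquad\partial_x(\mathsf A\tilde q)^x+\partial_z(\mathsf A\tilde q)^z\in\cH^k .
\end{equation}
In the vacuum, let $\tilde q=(\partial_x\phi,\partial_z\phi)$, and let $\mathsf A$ be the $(x,z)$ block of $A$. There \eqref{dc} holds with $H^k$ in place of $\cH^k$, because all the omitted terms contain $\partial_y$.

By \eqref{bcx}, the jumps of $\tilde q_x+2x\tilde q_z$ and of $\nu(\mathsf A\tilde q)$ across $\Gamma$ are combinations of $\nu$, $\partial_y\phi$ and the data. There is no additional source at the origin, since no nonzero distribution in $H^{-1}(\R^2)$ is supported at a point.

We pass to the coordinates $(x,d)$ with $d=z-x^2$, in which $V$ becomes $\partial_x$. We apply $V^kZ^I$ to the system and use Lemma~\ref{l:dc}. The commutators with $\mathsf A$ are placed in $f_3$. They are controlled by $(\mathrm P_k)$ if some factor $V$ falls on $\mathsf A$, and by induction on $|I|$ otherwise. This proves
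\begin{equation}\label{ell}
\nu\in H^{k+s-1/2}\quad\Longrightarrow\quad V^k\tilde q\in L^2_dH^s_x,\qquad s\in\{\tfrac12,1\}.
\end{equation}
Moreover, on either side of $\Gamma$, the system \eqref{dc} can be solved for the normal derivative:
\begin{equation}\label{normal}
\partial_z\tilde q=\mathsf M\,V\tilde q+f',
\end{equation}
where $\mathsf M$ is a coefficient, $f'\in\cH^k$ in the plasma, and $f'\in H^k$ in the vacuum.

At present \eqref{ell} applies with $s=\frac12$. By \eqref{normal}, $\partial_dV^k\tilde q\in L^2_dH^{-1/2}_x$ on either side. So both traces of $\tilde q$ lie in $H^k$. Consequently,
\begin{equation}\label{traces}
Q|_\Gamma\in H^k,\qquad\phi|_\Gamma\in H^{k+1}.
\end{equation}

\textbf{Step 3: Chord averages of $Q$.}
We claim that $\av{cQ}\in H^k$ for any coefficient $c$. The components of $Q$ are combinations of $\pi$, $q_y$, $\tilde q_x$ and $(\mathsf A\tilde q)^z$. The first two are handled by Step~1 and Lemma~\ref{l:chord}(2).

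Let $u$ be either of the last two, multiplied by a coefficient. By \eqref{dc}, $\partial_zu=\partial_xu'+f''$, where $u'$ is linear in $\tilde q$ and $f''\in\cH^k$. Integrating over the cap $\{x^2<z<\ell^2\}$ gives
\[
\av u(\ell^2)=\frac1{2\ell}\int_{-\ell}^{\ell}\Big((u+2xu')|_\Gamma+2x^2\av{f''}\Big)\,dx .
\]
The integrand belongs to $H^k$, by Step~2 and Lemma~\ref{l:chord}(1). The right side is $[\,\cdot\,]$ applied to a primitive of this integrand, so Lemma~\ref{l:chord}(4) proves the claim.

\medskip
\textbf{Step 4: The mean displacement.}
Let $w=(\eta^x,\eta^y)^0$. By Lemma~\ref{l:chord}(3), $(\eta^x,\eta^y)-w\in\cH^{k+1}$. Hence $w\in\cH^k$, and parts (1) and (2) of that lemma show that $x\eta^y|_\Gamma\in H^k$. Now \eqref{Q} gives, on $\Gamma$,
\[
V(\mu\eta^z)=\nu(Q)-2x\,\partial_y(\mu\eta^y)\in H^k .
\]
This holds across $x=0$, because \eqref{Q} also shows that $\eta^z\in H^1$ in the plasma, so that its trace has no jump. Therefore $\eta^z|_\Gamma\in H^{k+1}$, and $\eta^z\in\cH^{k+1}$ by \eqref{transport}. By Lemma~\ref{l:chord}(2) and (4),
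\begin{equation}\label{nu}
\nu+2x\,w^x\in H^{k+1}.
\end{equation}

Averaging the $x$ and $y$ components of \eqref{mom} over chords, we obtain
\[
\av{F_x}=[\pi|_\Gamma],\qquad\av{F_y/\mu}=\av{(\partial_y\Pi-q_x\partial_y\mu)/\mu}-[q_y|_\Gamma].
\]
The average on the right lies in $H^k$ by Steps~1 and 3. By \eqref{bcx}, \eqref{traces} and \eqref{nu}, modulo $H^k$ we have
\[
[\pi|_\Gamma]=-\big(\kappa(x)+\kappa(-x)\big)w^x,\qquad[q_y|_\Gamma]=-\big(\gamma_y(x)+\gamma_y(-x)\big)w^x .
\]
On the left, the term $C_2Q$ is handled by Step~3. In the remaining terms we may replace $\eta$ by $(w,0)$, with an error whose average lies in $H^k$. We arrive at an ordinary differential equation,
\[
\begin{pmatrix}\av{g_{xx}}&\av{g_{xy}}\\ \av{g_{yx}/\mu}&\av{g_{yy}/\mu}\end{pmatrix}\ddot w+c_1\dot w+c_0w\in H^k .
\]
Its coefficients are smooth even functions of $x$ which obey \eqref{coef}. The leading matrix is invertible for small $x$, since $g$ is positive definite. Since $w=0$ for $t\le0$, Duhamel's formula shows that $w\in H^k$. The required bounds follow by differentiating the equation and applying Gr\"onwall's inequality.

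Hence $xw\in H^{k+1}$. By Lemma~\ref{l:chord}(1) and \eqref{nu},
\[
\eta\in\cH^{k+1},\qquad\nu\in H^{k+1}.
\]

\textbf{Step 5: The magnetic field.}
We may now use \eqref{ell} with $s=1$, which gives $V^{k+1}\tilde q\in L^2$. By Lemma~\ref{l:chord}(5), in the plasma we must bound
\[
z^{(i+2l-k-1)_+/2}\,V^i\partial_z^l\tilde q,\qquad i+l\le k+1 .
\]
The case $l=0$ has just been treated. If $l\ge1$, then \eqref{normal} replaces one $\partial_z$ by $V$. This does not increase the power of $z$ which is needed, and the contribution of $f'$ is bounded by its $\cH^k$ norm. Induction on $l$ gives $\tilde q\in\cH^{k+1}$, and so $Q\in\cH^{k+1}$.

The same argument without weights gives $\tilde q\in H^{k+1}$ in the vacuum. Since $\nabla\partial_y\phi\in H^k$, we obtain $\nabla\phi\in H^{k+1}$. This proves $(\mathrm P_{k+1})$.

\medskip
The $y$ derivatives in \eqref{Hk} are light. So $(\mathrm P_k)$ for all $k$, together with Section~\ref{s:away}, implies \eqref{goal}. The proof of Theorem~\ref{t:tame} is complete.

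\section{Construction of regular solutions}\label{s:ex}

We now prove Theorem~\ref{t:main}. By compatibility and Borel's lemma, there is a smooth $U^a$ with the given data such that $\cF(U^a)$ is flat at $t=0$. Fix $T_0$ so small that the hypotheses of Section~\ref{s:high} hold on $[-T_0,T_0]$ for $U^a$ and for all small perturbations of it.

We consider $U$ on $[-T_0,T]$ with $U=U^a$ for $t\le0$. Then $\cF(U)$ is flat at $t=0$, and we redefine it to be zero for $t<0$. Let $W=W(U)$ be the variation whose good unknowns solve $L(\eta,\pi)=-\cF(U)$. Increase $r$ if necessary, and suppose that $\|U-U^a\|_{2r}$ and $\|W'\|_r$ are small. Lemmas~\ref{l:lin} and \ref{l:spaces}, Theorem~\ref{t:tame} and Taylor's formula give
\begin{align}
\|\cF(U)\|_m&\lesssim_m1+\|U\|_{m+r},\label{N1}\\
\|W\|_m&\lesssim_m\|\cF(U)\|_{m+r}+(1+\|U\|_{m+r})\|\cF(U)\|_r,\label{N2}\\
\|\cF(U+W')\|_0&\lesssim\|\cF(U)\|_r\|W\|_r+\|W'\|_r^2+\|W'-W\|_r .\label{N3}
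\end{align}

Let $\theta_n=\theta_0^{(3/2)^n}$, and define
\[
U_0=U^a,\qquad W_n=W(U_n),\qquad U_{n+1}=U_n+J_{\theta_n}W_n .
\]
We show by induction that $\|U_n-U^a\|_{2r}$ remains small and that
\begin{equation}\label{ind}
\|\cF(U_n)\|_0\le\theta_n^{-10}.
\end{equation}
The constants below do not depend on $\theta_0$ or on $T$. We first choose $\theta_0$ large, and then choose $T$ so small that \eqref{ind} holds for $n=0$.

By \eqref{N1}, \eqref{N2} and Lemma~\ref{l:spaces}(5),
\[
1+\|U_{n+1}\|_m\le C_m\theta_n^{2r}(1+\|U_n\|_m).
\]
Since $\prod_{i<n}\theta_i\le\theta_n^2$ and $C_m^n\lesssim_m\theta_n$, for every $m$ we have
\[
\|U_n\|_m+\|W_n\|_m+\|\cF(U_n)\|_m\lesssim_m\theta_n^{5r}.
\]
Interpolating with \eqref{ind} gives $\|\cF(U_n)\|_r\lesssim\theta_n^{-9}$, and hence $\|W_n\|_0\lesssim\theta_n^{-9}$. A second interpolation yields
\begin{equation}\label{Wn}
\|W_n\|_m\lesssim_m\theta_n^{-8}\qquad\text{for every }m .
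\end{equation}
By Lemma~\ref{l:spaces}(1) and (5), $\|W_n-J_{\theta_n}W_n\|_r\lesssim\theta_n^{-16}$. Thus \eqref{N3} gives
\[
\|\cF(U_{n+1})\|_0\le C\theta_n^{-16}\le\theta_{n+1}^{-10}.
\]
By \eqref{Wn}, $\|U_{n+1}-U^a\|_{2r}\lesssim\theta_0^{-8}$, which closes the induction. Also by \eqref{Wn}, $U_n$ converges in $C^\infty$, and the limit solves $\cF(U)=0$ on $[0,T]$. It is unique by Theorem~\ref{t:uniq}.

Finally, consider a convergent sequence of compatible data. The coordinates of Section~\ref{s:coord} and the family $\cZ$ may be chosen to converge as well. The Taylor coefficients at $t=0$ converge, so the functions $U^a$ may be chosen bounded in $C^\infty$. All the constants above are then uniform along the sequence, and so is $T$. The solutions are bounded in $C^\infty$, and they converge by compactness and uniqueness.

\section{Bald patches and nonexistence}\label{s:bald}

Here we prove Theorem~\ref{t:bald}. Let $\mathcal X_n$ be the set of $f_1\in\mathcal X$ for which there is a solution on $[0,1/n]$ whose $W^{s_0,\infty}$ norm is at most $\sqrt n$. For large $n$, such a solution satisfies the hypotheses of Theorem~\ref{t:diff}, and $\mathcal X_n$ is closed by the Arzel\`a--Ascoli theorem. Every force which admits a solution lies in $\mathcal X_n$ for all large $n$. By Baire's theorem, it suffices to show that these sets have empty interior.

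Suppose instead that $\mathcal X_n$ contains $f_1+h$ for all $h\in\mathcal X$ which are small in some $C^{s_1}$ norm, where $s_1\ge r_0$. Let $U$ be the solution for $f_1$. Use the coordinates of Section~\ref{s:coord} near a point where $\sigma<0$. The plasma then contains $\{z<0\}$, and the surface $\{z=0\}$ touches $\Gamma$ only along $x=0$. We will use a force concentrated on this surface. It is too small in $L^2$ to affect the vacuum field, but it launches an Alfv\'en wave of unit size.

\subsection{A concentrated force}
Let $h_0(t,x,y)$ be a smooth one-form with no $dz$ component, to be chosen later. It will be compactly supported in the chart, in the set $\{0<t<1/n,\ x\ne0\}$. Let $\chi\in C_c^\infty$ with $\chi(0)=1$. For large $\lambda$, push $h_0\chi(\lambda z)$ forward by $X$ and mollify at scale $\lambda^{-10}$. This gives $h_\lambda\in\mathcal X$ with
\[
X^*h_\lambda=h_0\,\chi(\lambda z)+O_{C^2}(\lambda^{-1}),\qquad\|h_\lambda\|_{C^{s_1}}\le\lambda^{s_2}
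\]
for some $s_2\ge1$. Put $\epsilon=\lambda^{-10s_2}$, and let $\tilde U$ be the solution for the force $f+f_1+\epsilon h_\lambda$. Let $(\eta,\pi)$ be the good unknowns of $\epsilon^{-1}(\tilde U-U)$. By \eqref{diffeq}, they solve \eqref{lin} with
\[
G=(h_0\chi(\lambda z),0,0,0)+o(1)
\]
uniformly, as $\lambda\to\infty$. By Corollary~\ref{c:l2}, the functions $\eta,\dot\eta,\ddot\eta,Q,\pi,\nabla\phi$ are $O(\lambda^{-1/2})$ in $L^2$. They are also $O(\epsilon^{-1})$ in $H^1$. Interpolating, we find $\varsigma\in(0,\frac12)$ such that
\begin{equation}\label{small}
\eta,\ \dot\eta,\ \ddot\eta,\ Q,\ \pi,\ \nabla\phi\ \longrightarrow0\qquad\text{in }H^\varsigma .
\end{equation}

\subsection{Traces which tend to zero}
The $z$ component of \eqref{mom}, the equation $\dv Q=0$, and \eqref{Q} express $\partial_z\Pi$, $\partial_zQ^z$ and $\partial_z\eta^z$ in terms of at most one $x$ or $y$ derivative of the quantities in \eqref{small}, up to an error which tends to zero uniformly. These three $z$ derivatives therefore tend to zero in $L^2_zH^{\varsigma-1}$. It follows that
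\begin{equation}\label{tr0}
(\Pi,Q^z,\eta^z)|_{z=0}\to0\qquad\text{in }H^{\varsigma-1/2}_{\mathrm{loc}} .
\end{equation}

Next, fix a nonzero test function $\vartheta(t,y)$ with small support in $\{0<t<1/n\}$. We claim that
\begin{equation}\label{qy0}
\iint\vartheta\,q_y|_{x=z=0}\,dt\,dy\to0 .
\end{equation}
By \eqref{bcx}, $q_y=\partial_y\phi+\gamma_y\eta^z+o(1)$ on $\Sigma$. Since $\nabla\phi\to0$ in $H^\varsigma$, the trace of $\phi$ on the curve $\Sigma$ tends to zero in $L^2$. For the second term, consider
\[
e(x,z)=\iint\vartheta'(t,y)\,\mu\eta^z\,dt\,dy,\qquad\vartheta'=\vartheta\,(\gamma_y/\mu)|_{x=z=0}.
\]
By \eqref{Q}, \eqref{small} and an integration by parts in $y$, we have $e\to0$ in $H^{1+\varsigma}$ near the origin in $\{z<0\}$. Hence $e(0,0)\to0$, which proves \eqref{qy0}.

\subsection{The wave on the grazing surface}
Restrict to $z=0$. Let $u=(\eta^x,\eta^y)$ and $\bar q=(q_x,q_y)$, and let $\bar g$ be the $(x,y)$ block of $g$. By \eqref{Q} and \eqref{mom},
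\begin{equation}\label{1d}
\begin{aligned}
&\bar q=\mu\bar g\,\partial_xu+c_3u+e_1,\\
&\bar g\ddot u-\mu\,\partial_x\bar q+c_1\dot u+c_2\partial_xu+c_0u=h_0-(\partial_x\Pi,\partial_y\Pi)+e_2 .
\end{aligned}
\end{equation}
Up to uniformly small errors, $e_1$ is a combination of $Q^z$ and $\eta^z$, and $e_2$ is a combination of $Q^z,\eta^z,\dot\eta^z,\ddot\eta^z$. This is a wave system for $u$ in the variables $(t,x)$, with $y$ as a parameter.

Let $\Psi$ solve the homogeneous adjoint system on each side of $x=0$, vanish after the support of $\vartheta$ in time, and have the following jumps across $x=0$:
\[
[\![\Psi]\!]=(0,\vartheta/\mu),\qquad[\![\mu\bar g\,\partial_x(\mu\Psi)+c_2^T\Psi]\!]=0 .
\]
The line $x=0$ is noncharacteristic. So these jumps can be lifted by a function which solves the adjoint system to high order at $x=0$, and $\Psi$ is then found by solving a backward Cauchy problem. It is piecewise $C^3$. By finite speed of propagation it stays in the chart for $t\ge0$, if $\vartheta$ is supported close to $t=0$. Since $\Psi\not\equiv0$ and $\Psi$ does not depend on $h_0$, we may choose $h_0$ so that $\int h_0\cdot\Psi\ne0$.

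Multiply \eqref{1d} by $\Psi$ and integrate by parts on each side of $x=0$, moving all derivatives onto $\Psi$. The term $\partial_x\Pi$ leaves no boundary contribution, because $\Psi^x$ is continuous. The error terms then pair the traces in \eqref{tr0} with piecewise $C^1$ functions. These belong to $H^{1/2-\varsigma}$, so the errors tend to zero. What remains is
\[
\iint\vartheta\,q_y|_{x=z=0}\,dt\,dy=\int h_0\cdot\Psi+o(1).
\]
This contradicts \eqref{qy0}, and proves Theorem~\ref{t:bald}.

\begin{proof}[Proof of Corollary~\ref{c:star}]
In the vacuum, $\Delta\psi-2\varpi^{-1}\partial_\varpi\psi=0$, and $\psi$ vanishes on the axis and at infinity. After changing its sign if necessary, the maximum of $|\psi|$ over the vacuum is a positive maximum of $\psi$, and it is attained on $\Gamma$. At that point $\beta=0$, and $\partial_n\psi<0$ by Hopf's lemma. If $s$ is arc length along the meridian, then
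\[
\sigma=-\varpi^{-2}\,\partial_n\psi\;\partial_s^2\psi<0 .\qedhere
\]
\end{proof}

\begin{remark}\label{r:flute}
Suppose that $\sigma>0$ and $a<0$ at a point of $\Sigma$. Take bump functions $c_1$ and $c_2$, with $c_1$ supported near that point and $c_2$ supported in $(1,2)$. Put $\chi=\lambda^{-1}\cos(\lambda y)\,c_1(y)\,c_2(z/\ell^2)$, and define a divergence-free field $\zeta$ by
\[
\mu\zeta^y=\partial_z\chi,\qquad\mu\zeta^z=-\partial_y\chi,\qquad\zeta^x|_{x=0}=0 .
\]
By \eqref{Q}, $\cL_b\zeta=0$. For $\lambda\gg\ell^{-2}$ we have $\|\zeta\|_{L^2}^2\approx\ell^3$, while
\[
\mathfrak a_0(\zeta,\zeta)+\int_\Gamma\beta M\zeta\cdot\zeta\le-c\,\ell+O(\ell^2).
\]
Letting $\ell\to0$, we see that the potential energy is not bounded from below relative to the $L^2$ norm.
\end{remark}

\appendix
\section{Function space theory and regularization operators}

\subsection{A lifting}
Let $z=|w|^2$, with $w\in\R^2$ or $w\in\R^3$. For a function $u$ of $z$ we have the pointwise equivalence
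\begin{equation}\label{lift}
|\nabla_w^nu|\approx\sum_{n/2\le l\le n}z^{l-n/2}|\partial_z^lu| .
\end{equation}
The upper bound is the chain rule. For the lower bound, evaluate at $w=\sqrt z\,e_1$. There, $\partial_1^{2l-n}\partial_2^{2n-2l}u$ is a nonzero multiple of $z^{l-n/2}\partial_z^lu$, plus terms of the same kind with smaller $l$. Now induct on $l$.

Taking $w\in\R^2$, we see that \eqref{Hk} is equivalent to the ordinary $H^k$ norm of $u(x,y,|w|^2)$ on the four dimensional domain $\{|x|<|w|\}$. This domain satisfies the cone condition. So the Leibniz rule, the Sobolev inequalities and the interpolation inequality
\begin{equation}\label{GN}
\|u\|_{\cH^k}^2\lesssim\|u\|_{\cH^{k-1}}\|u\|_{\cH^{k+1}}
\end{equation}
all hold in the scale $\cH^k$; see \cite[Chapters 4 and 5]{AF}.

\subsection{Proof of Lemma~\ref{l:chord}}
For (5), expand $V^i$ in terms of $\partial_x$, or conversely, and use $|x|\le\sqrt z$. The first bound in (4) follows from $[h](x)=\frac12\int_{-1}^1h'(\theta x)\,d\theta$, and the second from $(xh)'=h+Sh$.

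For the upper bounds in (1) and (2) we may assume that $u$ is smooth. Indeed, the translates $u(x,z+\epsilon)$ are smooth and bounded in $\cH^k$, since the weights increase with $z$. Let
\[
h(\ell)=\av u(\ell^2)=\frac12\int_{-1}^1u(\theta\ell,\ell^2)\,d\theta .
\]
Differentiating in the lifted variables, and using $dx\,dz=2\ell^2\,d\theta\,d\ell$, gives $\|\ell h^{(i)}\|_{L^2}\lesssim\|u\|_{\cH^i}$. Hardy's inequality gives $\|h^{(i-1)}\|_{L^2}\le2\|\ell h^{(i)}\|_{L^2}$. This proves the bounds for $\av u$ in (1) and (2).

If $u=u(z)$, then by \eqref{lift} with $w\in\R^3$, the norm $\|u\|_{\cH^k}$ is equivalent to the $H^k(\R^3)$ norm of the radial function $h(|w|)$. By the Fourier transform, the latter is comparable to $\|xh\|_{H^k(\R)}$. This completes (1).

For the trace in (2), part (5) reduces us to the case $k=0$. There we use
\[
|u(\pm\ell,\ell^2)-\av u(\ell^2)|^2\le2\ell\int_{-\ell}^\ell|\partial_xu(x,\ell^2)|^2\,dx,
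\]
and integrate in $\ell$.

For (3), let $G=\partial_xu$ and $u'=u-u^0=x\int_0^1G(\theta x,z)\,d\theta$. The averaging operator here is bounded on the weighted $L^2$ spaces in question, because $\int_0^1\theta^{-1/2}d\theta<\infty$. The terms of $\|u'\|_{\cH^{k+1}}$ which contain $\partial_x$ are terms of $\|G\|_{\cH^k}$. For $\partial_z^lu'$ with $l\le k$, the factor $|x|\le\sqrt z$ supplies the missing weight. For $l=k+1$ we use
\[
2z\,\partial_z^{k+1}u'=\partial_z^k(Su'-xG)-2k\,\partial_z^ku',\qquad Su'=x\int_0^1(SG+G)(\theta x,z)\,d\theta,
\]
and again $|x|\le\sqrt z$.

\subsection{Proof of Lemma~\ref{l:spaces}}
Part (1) is immediate from \eqref{Hk}, and (3) is Sobolev's inequality on the lifted domain.

For (2), terms with $k\ge1$ are handled by \eqref{GN}. For terms with $k=0$, let $n_l=\max_{|I|\le l}\|Z^Iu\|_{L^2}$. Then $n_l^2\lesssim n_{l-1}n_{l+1}$. This follows by integrating a spatial field by parts, since it is tangent to $\Gamma$, or from the one dimensional interpolation inequality for $\partial_t$. Iterating, $n_m^2\lesssim n_{m-K}n_{m+K}$.

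For (4), an ordinary derivative maps $\cH^{k+2}$ to $\cH^k$, and it commutes with $Z^I$ up to terms of the same kind. Traces are bounded by Lemma~\ref{l:chord}(2). Products and compositions are estimated by the Leibniz rule together with (2) and (3). For the harmonic extension and for the exterior Neumann problem, apply $Z^I$ to the weak formulation, which is legitimate because $\cZ$ is tangent to $\Gamma$. Then use the standard $H^k$ estimates and induction on $|I|$ and $k$. Each of these operations loses a fixed weight.

For (5), use a partition of unity. In each space-time chart set
\[
J_\theta u(P)=\int\varphi(\omega)\,u(P+\omega/\theta)\,d\omega .
\]
Here $\varphi\in C_c^\infty$ has integral one and vanishing moments of orders $1,\dots,7$. It is supported in a cone of directions which point backward in time and into $\Omega$. Near $\Sigma$ we require $\omega_z>|\omega_x|$. The approximation bound then follows from Taylor's formula.

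Consider more generally the operators $J'_\theta$ of this form whose kernel also depends smoothly on $P$ and on $\theta^{-1}$. They are uniformly bounded on $\cH^k$, because the translations increase $z$. For any smooth vector field $Z$, integration by parts in $\omega$ gives
\[
ZJ'_\theta=J'_\theta Z+J''_\theta,\qquad ZJ'_\theta=\theta J'''_\theta,
\]
with $J''_\theta$ and $J'''_\theta$ in the same class. The first identity shows that $J_\theta$ is bounded for each norm $\|\cdot\|_m$. The second removes one light derivative at the cost of a factor $\theta$. Applied to $\partial_x$, $\partial_y$ or $\partial_z$, it also gives $\|J'_\theta u\|_{\cH^{k+1}}\lesssim\theta\|u\|_{\cH^k}$. This proves the remaining bound.

\begin{thebibliography}{99}
\bibitem{AF} R. Adams and J. Fournier, \emph{Sobolev spaces}, 2nd ed., Academic Press, 2003.
\bibitem{A} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).
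\bibitem{BFKK} I. Bernstein, E. Frieman, M. Kruskal and R. Kulsrud, \emph{An energy principle for hydromagnetic stability problems}, Proc. Roy. Soc. London A 244 (1958).
\bibitem{Chen} S. Chen, \emph{Initial boundary value problems for quasilinear symmetric hyperbolic systems with characteristic boundary}, Front. Math. China 2 (2007).
\bibitem{F} V. C. A. Ferraro, \emph{On the equilibrium of magnetic stars}, Astrophys. J. 119 (1954).
\bibitem{GW} X. Gu and Y. Wang, \emph{On the construction of solutions to the free-surface incompressible ideal magnetohydrodynamic equations}, J. Math. Pures Appl. 128 (2019).
\bibitem{HL} C. Hao and T. Luo, \emph{A priori estimates for free boundary problem of incompressible inviscid magnetohydrodynamic flows}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{HY} C. Hao and S. Yang, \emph{Hadamard well-posedness and nonuniform dependence for the incompressible free-boundary ideal MHD equations}, arXiv:2610.26268.
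\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, \emph{Sharp well-posedness for the free boundary MHD equations}, arXiv preprint, December 2024.
\bibitem{IT} M. Ifrim and D. Tataru, \emph{The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach}, Ann. Inst. H. Poincar\'e C 41 (2024).
\bibitem{Lee} U. Lee, \emph{R-modes of a neutron star with a magnetic dipole field}, arXiv:astro-ph/0411784.
\bibitem{Lin} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. 162 (2005).
\bibitem{LX} S. Liu and Z. Xin, \emph{On the free boundary problems for the ideal incompressible MHD equations}, Calc. Var. Partial Differential Equations (2025).
\bibitem{LW} B. C. Low and R. Wolfson, \emph{Spontaneous formation of electric current sheets and the origin of solar flares}, Astrophys. J. 324 (1988).
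\bibitem{MTT} A. Morando, Y. Trakhinin and P. Trebeschi, \emph{Local existence of MHD contact discontinuities}, arXiv:1612.04123.
\bibitem{NT} T. Nishitani and M. Takayama, \emph{Characteristic initial boundary value problems for symmetric hyperbolic systems}, Osaka J. Math. 35 (1998), 629--657.
\bibitem{S} P. Secchi, \emph{A symmetric positive system with nonuniformly characteristic boundary}, Differential Integral Equations 11 (1998).
\bibitem{ST} P. Secchi and Y. Trakhinin, \emph{Well-posedness of the plasma-vacuum interface problem}, Nonlinearity 27 (2014).
\bibitem{Sid} T. Sideris, \emph{Global existence and asymptotic behavior of affine motion of 3D ideal fluids surrounded by vacuum}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{SWZ} Y. Sun, W. Wang and Z. Zhang, \emph{Well-posedness of the plasma-vacuum interface problem for ideal incompressible MHD}, Arch. Ration. Mech. Anal. 234 (2019).
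\bibitem{TPD} V. Titov, E. Priest and P. D\'emoulin, \emph{Conditions for the appearance of ``bald patches'' at the solar surface}, Astron. Astrophys. 276 (1993).
\bibitem{WX1} Y. Wang and Z. Xin, \emph{Global well-posedness of free interface problems for the incompressible inviscid resistive MHD}, Comm. Math. Phys. 388 (2021).
\bibitem{WX2} Y. Wang and Z. Xin, \emph{Existence of multi-dimensional contact discontinuities for the ideal compressible magnetohydrodynamics}, arXiv:2112.08580.
\bibitem{YM} T. Yanagisawa and A. Matsumura, \emph{The fixed boundary value problems for the equations of ideal magnetohydrodynamics with a perfectly conducting wall condition}, Comm. Math. Phys. 136 (1991).
\bibitem{Z} E. Zehnder, \emph{Generalized implicit function theorems with applications to some small divisor problems. I}, Comm. Pure Appl. Math. 28 (1975).
\end{thebibliography}

\end{document}
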